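\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\bH{\mathbf{H}}
\def\eps{\varepsilon}
\def\dd{\,\mathrm{d}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\En}{En}

\title{Furstenberg Sets in Measure-Preserving Flows:\\ A Kakeya Inequality Without Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\R^n$ act on a probability space, preserving the measure. Suppose that almost every point lies on a line of its orbit along which a set $S$ has density at least $\lambda$. We prove that $S$ has measure at least $(\lambda/C)^n$, with $C$ an absolute constant. This is the type of bound that the polynomial method gives over finite fields. Its Euclidean counterpart at a fixed scale is false, because a logarithm must be lost. The theorem follows from an entropy inequality which says that this logarithm is, up to a constant, the \emph{total} loss over all scales. In place of polynomials, the proof uses the energy of the quaternionic Monge--Amp\`ere equation, which becomes superharmonic once time is extended from $\R$ to $\R^3$.
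\end{abstract}

\section{Introduction}

A \emph{flow} is a jointly measurable action $(T^a)_{a\in\R^n}$ of $\R^n$ on a standard probability space $(\cX,P)$ that preserves $P$. Examples include translations of a torus, horospherical actions on spaces of lattices, and shifts of stationary random fields. For a subspace $V\subset\R^n$, let $E_V$ be the conditional expectation onto the functions invariant under $V$. By the ergodic theorem, $E_V1_S(\omega)$ is the density of the set $S$ on the flat $\{T^a\omega: a\in V\}$.

Let $1\le k<n$ and $0<\lambda\le 1$. We call $S\subset\cX$ a \emph{$(k,\lambda)$-Furstenberg set} if there is a countable family $\cV$ of $k$-dimensional subspaces with $\sup_{V\in\cV}E_V1_S\ge\lambda$ almost everywhere. Thus we ask for a rich flat through almost every point, which is the Nikodym form of the problem. The usual form, with one flat in each direction, makes no sense in a flow, where a single flat is typically a null set. Let $K(n,k,\lambda)$ be the infimum of $P(S)$ over all such sets in all flows.

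The model for this problem is the finite field case. After the work of Dvir \cite{Dvir} and of Dvir, Kopparty, Saraf and Sudan \cite{DKSS}, it is known that a set $S\subset\F_q^n$ with $\lambda q$ points on a line in every direction satisfies
\begin{equation}\label{eq:ff}
|S|/q^n\ge 2^{-n}\lambda^n .
\end{equation}
Ellenberg, Oberlin and Tao \cite{EOT} proved the corresponding maximal inequalities, and Bukh and Chao \cite{BC} found the sharp constant for $\lambda=1$. Dhar, Dvir and Lund \cite{DDL} recast (\ref{eq:ff}) as a statement about entropy and extended it to $k$-flats by recursion. What makes (\ref{eq:ff}) special is that nothing in it depends on $q$.

In $\R^n$, lines are replaced by tubes of width $\delta$. The analogue of (\ref{eq:ff}) is the Kakeya maximal conjecture, whose restricted form reads
\begin{equation}\label{eq:euclid}
|S|\ge c_{n,\eps}\,\delta^{\eps}\lambda^n\qquad\text{for every }\eps>0 .
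\end{equation}
C\'ordoba \cite{Cordoba} proved this in the plane. Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$, and the preprints \cite{OA3,OA4} treat the maximal conjecture in $\R^3$ and the set conjecture in $\R^4$. A recent manuscript on local smoothing is reported in \cite{Kulkarni} to settle the Kakeya conjecture in all dimensions. We use none of these results.

The factor $\delta^\eps$ in (\ref{eq:euclid}) cannot be replaced by a constant. Besicovitch's construction forces a loss of a power of $\log(1/\delta)$ (see \cite{Keich}). Lines in a flow are infinitely long, so transferring a Euclidean bound to flows requires letting $\delta\to0$. No bound at a single scale, however sharp, survives this transfer. Our main result is that flows nevertheless behave like finite fields.

\begin{theorem}\label{thm:main}
There is an absolute constant $C\ge1$ such that, for every $n\ge2$, every flow of $\R^n$, every countable family $\cV$ of one-dimensional subspaces, every $f\ge0$ and every $\lambda>0$,
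\[
P\Big(\sup_{V\in\cV}E_Vf>\lambda\Big)\le \frac{C^n}{\lambda^n}\int f^n\dd P .
\]
In particular, $K(n,1,\lambda)\ge C^{-n}\lambda^n$.
\end{theorem}

For $n=2$ this follows from orthogonality, and for translations of a torus it is closely related to the finite field theorem. For general flows with $n\geq 3$ we know of no earlier bound that is independent of the number of directions. As in \cite{DDL}, a recursion handles flats of higher dimension.

\begin{theorem}\label{thm:flats}
Let $1\le k<n$ and $n-k+1<p<\infty$. For every flow of $\R^n$, every countable family $\cV$ of $k$-dimensional subspaces and every $f\ge0$,
\[
\Big\|\sup_{V\in\cV}E_Vf\Big\|_p\le (2C)^k\Big(\frac{p}{p-(n-k+1)}\Big)^{k/p}\|f\|_p .
\]
\end{theorem}

Both theorems come from a finitary inequality, Theorem~\ref{thm:entropy} below. It concerns the entropy at resolution $\delta$ of $X+sY$, where $X$ is a uniform point of a torus and $Y$ is a velocity depending arbitrarily on $X$. Between $s=\delta$ and $s=1$ there are about $\log(1/\delta)$ time scales. We show that their losses \emph{add up} to $O(\log(1/\delta))$, so a typical scale loses only a constant.

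Keeping just the top scale gives the Nikodym form of (\ref{eq:euclid}), with $\log(1/\delta)^{1-n}$ in place of $\delta^\eps$. So the argument contains a short proof of the Kakeya conjecture in every dimension. We do not claim that consequence as new. What we claim is the summation over scales, and the bounds without loss that it gives.

The same inequality gives a differentiation theorem along vector fields that are merely measurable.

\begin{theorem}\label{thm:diff}
Let $n\ge2$, let $A>1$, and let $v:\R^n\to S^{n-1}$ be any Borel map. Let $\tau(x,r)$ be the $r^A$-neighborhood of the segment $\{x+sv(x):|s|\le r\}$. For every $f\in L^n(\R^n)$,
\[
\frac{1}{\log(1/\eta)}\int_\eta^{1/2}\Big(\frac1{|\tau(x,r)|}\int_{\tau(x,r)}|f-f(x)|\Big)\frac{\dd r}{r}\longrightarrow0
\qquad\text{in }L^1_{\rm loc}(\R^n)\text{ as }\eta\to0 .
\]
\end{theorem}

Our results fall short in two respects. We do not obtain the constant $2$ of (\ref{eq:ff}). We also do not know whether the exponent $n$ in Theorem~\ref{thm:main} is optimal for flows. The lattice examples behind Zhang's conjecture on Furstenberg sets in $\R^n$ \cite{Zhang} suggest $(n+1)/2$, and we do not prove that conjecture.

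The proof imitates the method of multiplicities. Let $d=n-1$. In \cite{DKSS,DDL} one makes a polynomial vanish to prescribed orders and then counts its zeros along lines. Here the polynomial is replaced by a solution of the quaternionic Monge--Amp\`ere equation, which has a logarithmic pole of strength proportional to $\rho^{1/d}$ where the lines have density $\rho$. The count of zeros is replaced by the superharmonicity of its energy.

Several ideas are borrowed. The use of Monge--Amp\`ere equations to create poles is due to Demailly \cite{Demailly}. The energy is the quaternionic version of that of Berman, Boucksom, Guedj and Zeriahi \cite{BBGZ}, and its second variation is modeled on Berndtsson's positivity theorem \cite{Berndtsson}. Embedding the time variable in a larger space with a potential theory was suggested by Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Arsovski}. The only deep result we use is Alesker's existence theorem \cite{Alesker}.

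\paragraph{Organization:} Section~\ref{sec:prelim} collects the facts we need about the Monge--Amp\`ere operator and superharmonic functions. Section~\ref{sec:entropy} states the entropic bound and derives Theorem~\ref{thm:main} from it. We show in Section~\ref{sec:super} that the energy is superharmonic, and prove the entropic bound in Section~\ref{sec:proof}. Theorems~\ref{thm:flats} and~\ref{thm:diff} are proved in Sections~\ref{sec:flats} and~\ref{sec:diff}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d\ge1$ and $\T^d=\R^d/\Z^d$. Logarithms are natural. We write $C_d$ for constants that depend only on $d$ and may change from line to line. The constants $C,C_0,C_1$ are absolute.

\subsection{The quaternionic Monge--Amp\`ere operator}

We use the formalism of Alesker and Verbitsky \cite{AV}, written in coordinates. Let $M=\C^{2d}/(\Z+i\Z)^{2d}$, with coordinates $(z,w)\in\C^d\times\C^d$ and Haar probability measure. A \emph{form} is an element of the exterior algebra generated by the $dz_l$ and $dw_l$, with smooth complex coefficients. Put
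\[
\partial=\sum_l\big(dz_l\wedge\partial_{z_l}+dw_l\wedge\partial_{w_l}\big),\qquad
\partial_J=\sum_l\big(dw_l\wedge\partial_{\bar z_l}-dz_l\wedge\partial_{\bar w_l}\big),\qquad
\Omega=\sum_l dz_l\wedge dw_l .
\]
The operators $\partial$ and $\partial_J$ are anticommuting antiderivations of square zero. The integral of a $2d$-form $\alpha$ means the integral of the function $\alpha/\Omega^d$. It vanishes when $\alpha$ is $\partial$-exact or $\partial_J$-exact.

For a vector $\xi=(\alpha,\beta)\in\C^d\times\C^d$, let $j\xi=(-\bar\beta,\bar\alpha)$. For a $1$-form $\gamma$, define $J\gamma$ by $(J\gamma)(\xi)=-\overline{\gamma(j\xi)}$. Then $J$ is antilinear, $J\,dz_l=dw_l$, $J\,dw_l=-dz_l$, and for every function $f$,
\begin{equation}\label{eq:J}
J\partial f=\partial_J\bar f,\qquad J\partial_Jf=-\partial\bar f .
\end{equation}

For a smooth real function $u$ on $M$, put
\[
\Omega_u=\Omega+\partial\partial_Ju,\qquad \MA(u)=\Omega_u^d/\Omega^d .
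\]
Then $\partial\Omega_u=\partial_J\Omega_u=0$ and $\int\MA(u)=1$. Let $\Lev u(\xi)=\nabla_\xi\overline{\nabla_\xi}\,u$ be the Levi form, where $\nabla_\xi=\alpha\cdot\partial_z+\beta\cdot\partial_w$. Expanding the definitions gives
\begin{equation}\label{eq:h}
h_u(\xi):=\Omega_u(\xi,j\xi)=|\xi|^2+\Lev u(\xi)+\Lev u(j\xi).
\end{equation}
We call $u$ \emph{admissible} if the Hermitian form $h_u$ is positive definite everywhere. The admissible functions form a convex set.

\begin{lemma}\label{lem:linear}
Let $u$ be admissible. Then $\MA(u)=\sqrt{\det h_u}$. Moreover, if $|\gamma|_u$ denotes the norm of a $1$-form $\gamma$ dual to $h_u$, then
\[
d\;\gamma\wedge J\gamma\wedge\Omega_u^{d-1}=|\gamma|_u^2\,\Omega_u^d .
\]
\end{lemma}
\begin{proof}
The function $\MA(u)$ is the Pfaffian of $\Omega_u$, normalized to equal $1$ at $\Omega$. Its square is therefore $\det h_u$. It is positive because it does not vanish along the segment from $\Omega$ to $\Omega_u$.

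The map $j$ is antiunitary for $h_u$, and $\xi$ is orthogonal to $j\xi$. So at each point there is an orthonormal basis $e_1,je_1,\dots,e_d,je_d$. Its dual basis has the form $\theta_1,J\theta_1,\dots,\theta_d,J\theta_d$, and $\Omega_u=\sum\theta_l\wedge J\theta_l$. If $\gamma=\sum (a_l\theta_l+b_lJ\theta_l)$, then the coefficient of $\theta_l\wedge J\theta_l$ in $\gamma\wedge J\gamma$ is $|a_l|^2+|b_l|^2$. The identity follows.
\end{proof}

If $u$ depends only on $w$, then (\ref{eq:h}) is block diagonal, and $\MA(u)=\det(I+\Lev u)$ with the Levi form taken in $\C^d$.

The linearization of $\MA$ at $u$ is $\cL_uf=d\,\partial\partial_Jf\wedge\Omega_u^{d-1}/\Omega^d$. Integration by parts gives
\begin{equation}\label{eq:B}
B_u(f,g):=-\int f\,\cL_ug=d\int\partial f\wedge\partial_Jg\wedge\Omega_u^{d-1}.
\end{equation}
Integrating by parts in $\partial_J$ instead shows that $B_u$ is symmetric. If $u$ is admissible and $f$ is real, then (\ref{eq:J}) and Lemma~\ref{lem:linear} give $B_u(f,f)=\int|\partial f|_u^2\,\MA(u)\ge0$. Lemma~\ref{lem:linear} also shows that $\cL_u$ is then elliptic, and its kernel consists of the constants.

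The following is the case of a flat torus in \cite{Alesker}.

\begin{theorem}[Alesker]\label{thm:alesker}
For every smooth, strictly positive probability density $\mu$ on $M$, there is a smooth admissible $u$ with $\MA(u)=\mu$.
\end{theorem}

\subsection{The energy}

Define $\cE(u)=\int_0^1\int u\,\MA(\kappa u)\dd\kappa$. Since $B_u$ is symmetric, the derivative of $\cE$ at $u$ in the direction $f$ is
\[
\int_0^1\frac{\mathrm d}{\mathrm d\kappa}\Big(\kappa\int f\,\MA(\kappa u)\Big)\dd\kappa=\int f\,\MA(u).
\]
The second derivative is $-B_u(f,f)$. Hence, for admissible $u$ and $v$,
\begin{equation}\label{eq:concave}
\cE(u)\le\cE(v)+\int(u-v)\,\MA(v).
\end{equation}

\begin{definition}[Energy]
The \emph{energy} of a smooth positive probability density $\mu$ on $M$ is
\[
\En(\mu)=\sup_{u\ \text{\rm admissible}}\Big(\cE(u)-\int u\,\mu\Big).
\]
\end{definition}

Taking $u=0$ shows that $\En(\mu)\ge0$. By (\ref{eq:concave}), the supremum is attained at any admissible solution of $\MA(u)=\mu$. The expression in parentheses is unchanged when a constant is added to $u$.

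Taking the trace in (\ref{eq:h}) shows that the Laplacian of an admissible function is at least $-C_d$. The Green function of $M$ is integrable and bounded below, so
\begin{equation}\label{eq:L1}
\int(-u)\le C_d\qquad\text{for every admissible $u$ with }\max u=0 .
\end{equation}

\subsection{Superharmonic functions near a line}

We write points of $\R^3$ as $t=(s,\tau)\in\R\times\C$.

\begin{lemma}\label{lem:line}
Let $F\ge0$ be smooth and superharmonic on the closed ball of radius $4$ about $0$ in $\R^3$. Let $0<\eta\le\delta\le1/2$. Then
\[
\int_\delta^1\Big(\frac1{\pi\eta^2}\int_{|\tau|\le\eta}F(s,\tau)\dd\tau\Big)\frac{\dd s}{s}\le C_0\log(1/\eta)\,F(0).
\]
\end{lemma}
\begin{proof}
Let $G$ be the Green function of the ball, normalized so that $0\le G(t,t')\le 1/|t-t'|$ and $G(0,t')=1/|t'|-1/4$. The function $F$ is the sum of a nonnegative harmonic function and a positive superposition of the functions $G(\cdot,t')$. It suffices to prove the bound for each of these.

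Every point $t=(s,\tau)$ in the integral has $|t|\le2s\le2$. So Harnack's inequality gives the bound for the harmonic part, and for $G(\cdot,t')$ when $|t'|\ge3$.

Now let $t'=(s',\tau')$ with $a=|t'|<3$, so that $G(0,t')\ge1/(4a)$. If $s\le a/4$, then $|t-t'|\ge a/2$. This range of $s$ contributes at most $(2/a)\log(1/\delta)$. If $s>a/4$, then $1/s\le4/a$, and the mean of $1/|t-t'|$ over the disc is at most $\min(1/|s-s'|,\,2/\eta)$. This range contributes at most $(4/a)(2+2\log(2/\eta))$.
\end{proof}

\section{Entropy formulation of the problem}\label{sec:entropy}

For a random variable $R$ on $\T^d$ with density $\rho$, the R\'enyi entropy of order $1+1/d$ is
\[
\bH(R)=-d\,\log\int_{\T^d}\rho^{1+1/d}.
\]
It is at most $0$, with equality for the uniform distribution.

To measure entropy at resolution $\delta$, we add noise. Let $\zeta_\delta$ be a random vector in $\R^d$, independent of everything else, with density proportional to $\exp(-\sqrt{1+|x/\delta|^2})$. Let $\varphi$ be the density of $\zeta_\delta$ modulo $\Z^d$. For $\delta\le1$ we have
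\begin{equation}\label{eq:noise}
\varphi\le C_d\,\delta^{-d},\qquad|\nabla\varphi|\le\varphi/\delta,\qquad\|D^2\varphi\|\le2\varphi/\delta^2 .
\end{equation}

\begin{theorem}[Entropic bound]\label{thm:entropy}
There is an absolute constant $C_1\ge1$ with the following property. Let $X$ be uniform on $\T^d$, and let $Y$ be a random vector in $\R^d$ with $|Y|\le1$, depending on $X$ in any way. If $\delta$ is small enough in terms of $d$ only, then
\[
\int_\delta^1 e^{-\bH(X+sY+\zeta_\delta)/d}\,\frac{\dd s}{s}\le C_1\log(1/\delta).
\]
\end{theorem}

We write $\rho_s$ for the density of $X+sY+\zeta_\delta$, and
\[
\Lambda_s=\int\rho_s^{1+1/d}\ge1,\qquad L=\log(1/\delta).
\]
The theorem says that the mean of $\Lambda_s$ for the probability measure $\mathrm ds/(Ls)$ on $[\delta,1]$ is at most $C_1$. The exponents $1+1/d$ and $n=d+1$ are conjugate. So H\"older's inequality gives, for any functions $F_s\ge0$ on $\T^d$,
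\begin{equation}\label{eq:holder}
\frac1L\int_\delta^1\E\,F_s(X+sY+\zeta_\delta)\,\frac{\dd s}s\le C_1\Big(\frac1L\int_\delta^1\int_{\T^d}F_s^{\,n}\;\frac{\dd s}{s}\Big)^{1/n}.
\end{equation}
When $F_s$ is supported on $s\in[1/2,1]$, this is a Nikodym maximal estimate with loss $L^{(n-1)/n}$. A projective transformation turns it into a Kakeya estimate, as in \cite{Tao}. For Theorem~\ref{thm:main} we need all the scales.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By monotone convergence, we may assume that $\cV$ is finite and $f$ is bounded. We first show, by Calder\'on's transference method \cite{Calderon}, that
\begin{equation}\label{eq:L1bound}
\int\max_{V\in\cV}E_Vf\dd P\le C_1\|f\|_n .
\end{equation}

Choose linear coordinates $\R^n=\R\times\R^d$ in which every $V\in\cV$ is spanned by a vector $(1,y)$ with $|y|\le1$. Let $y(\omega)$ be a measurable choice of the $y$ that attains the maximum at $\omega$. Fix a small $r>0$, let $R$ be large, and put $\delta=r/R$. For each $\omega$, apply (\ref{eq:holder}) with $X$ uniform on $[0,1)^d$ and with
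\[
Y=y\big(T^{(0,RX)}\omega\big),\qquad F_s(x)=f\big(T^{(Rs,Rx)}\omega\big)\quad\text{for }x\in[0,1)^d,
\]
where $F_s$ is extended periodically. Then integrate over $\omega$. By Jensen's inequality, the right side of (\ref{eq:holder}) integrates to at most $C_1\|f\|_n$.

Consider the left side. The point $X+sY+\zeta_\delta$ leaves $[0,1)^d$ with probability at most $C_d(s+\delta)$. Ignoring the periodization therefore changes the left side by at most $C_d\|f\|_\infty/L$. Substitute $\omega$ for $T^{(0,RX)}\omega$, and note that $R\zeta_\delta$ has the law of $\zeta_r$. With $f_r=\E\,f\circ T^{(0,\zeta_r)}$, we obtain
\[
\int\frac1{\log(R/r)}\int_r^R f_r\big(T^{s(1,y(\omega))}\omega\big)\frac{\dd s}{s}\dd P(\omega)\le C_1\|f\|_n+\frac{C_d\|f\|_\infty}{\log(R/r)} .
\]
For each of the finitely many values of $y$, the spectral theorem shows that the inner average converges in $L^2$ to $E_Vf_r$ as $R\to\infty$. Also $f_r\to f$ in $L^2$ as $r\to0$. This proves (\ref{eq:L1bound}).

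To pass to weak type, we use independent copies, in the manner of Sawyer \cite{Sawyer}. Let $\alpha=P(\max_VE_Vf>\lambda)$. We may assume $\alpha>0$. Put $N=\lceil1/\alpha\rceil\le2/\alpha$. On $\cX^N$ with the diagonal action, let $F(\omega_1,\dots,\omega_N)=\max_if(\omega_i)$.

By the ergodic theorem, $E_VF\ge (E_Vf)(\omega_i)$ for each $i$. Hence $\max_VE_VF>\lambda$ on a set of measure at least $1-(1-\alpha)^N\ge1/2$. Since $\|F\|_n^n\le N\|f\|_n^n$, applying (\ref{eq:L1bound}) to $F$ gives
\[
\lambda/2\le C_1(2/\alpha)^{1/n}\|f\|_n .
\]
The theorem follows with $C=4C_1$.
\end{proof}

\section{Superharmonicity of the energy}\label{sec:super}

In this section, time ranges over $\C^2$. This is the only step that uses the fact that the trajectories are straight lines.

\begin{theorem}\label{thm:super}
Let $(Z,Y)$ be a random element of $M\times\R^d$ with $|Y|\le1$. For $t=(t_1,t_2)\in\C^2$, let $Z_t=Z+(t_1Y,t_2Y)$. Suppose that $Z_t$ has a density $q_t$ which is smooth jointly on $\C^2\times M$. Let $0<m<1$ and $\mu_t=1-m+mq_t$. Then $\En(\mu_t)$ is a smooth function of $t$, and
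\[
\Delta_t\En(\mu_t)\le4 .
\]
\end{theorem}
\begin{proof}
Fix a time, and solve $\MA(u)=\mu_t$ there by Theorem~\ref{thm:alesker}. The operator $\cL_u$ is symmetric and elliptic, and its kernel is the constants. It is therefore an isomorphism between H\"older spaces of functions of mean zero. By the implicit function theorem, $u$ extends to a smooth family $u_t$ of admissible solutions for nearby times.

Hence $\En(\mu_t)=\cE(u_t)-\int u_t\mu_t$ is smooth. The derivative of $\cE$ at $u_t$ is integration against $\mu_t$, so
\[
\partial_{\bar t_i}\En(\mu_t)=-\int u_t\,\partial_{\bar t_i}\mu_t .
\]
Put $a=\partial_{t_1}u_t$ and $b=\partial_{t_2}u_t$, and write $u=u_t$. Differentiating $\MA(u_t)=\mu_t$ gives $\partial_{\bar t_1}\mu_t=\cL_u\bar a$ and $\partial_{\bar t_2}\mu_t=\cL_u\bar b$. Thus
\[
\tfrac14\Delta_t\En(\mu_t)=S-\sum_{i=1}^2\int u\,\partial_{t_i}\partial_{\bar t_i}\mu_t,\qquad\text{where }S=B_u(\bar a,a)+B_u(\bar b,b).
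\]

For a fixed smooth function $f$ we have $\int f\mu_t=(1-m)\int f+m\,\E f(Z_t)$. Differentiate this twice in $t$, and then take $f=u$. The sum above becomes $m\,\E[\Lev u(Y,0)+\Lev u(0,Y)]$, with the Levi form evaluated at the point $Z_t$. Since $Y$ is real, $j(0,Y)=(-Y,0)$. So (\ref{eq:h}) gives
\begin{equation}\label{eq:laplace}
\tfrac14\Delta_t\En(\mu_t)=S-m\,\E\,h_u(0,Y)+m\,\E|Y|^2 .
\end{equation}
It remains to show that $S\le m\,\E\,h_u(0,Y)$. To do so, we compute $S$ in two ways in terms of the $1$-form
\[
\gamma=\partial_Ja+\partial\bar b .
\]

First, by (\ref{eq:J}) we have $J\gamma=-\partial\bar a+\partial_Jb$. Therefore
\[
\gamma\wedge J\gamma=\partial\bar a\wedge\partial_Ja+\partial\bar b\wedge\partial_Jb+\partial_J(a\,\partial_Jb)-\partial(\bar b\,\partial\bar a).
\]
Multiply by $d\,\Omega_u^{d-1}$ and integrate. The last two terms disappear. By Lemma~\ref{lem:linear} and (\ref{eq:B}),
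\begin{equation}\label{eq:S1}
S=\int|\gamma|_u^2\,\mu_t\ \ge\ m\,\E\,|\gamma|_u^2(Z_t).
\end{equation}

Second, $\partial_{\bar t_1}\mu_t=\cL_u\bar a$ and $\partial_{t_2}\mu_t=\cL_ub$. Hence
\begin{equation}\label{eq:S2}
S=-\int a\,\partial_{\bar t_1}\mu_t-\int\bar b\,\partial_{t_2}\mu_t
=-m\,\E\big[Y\cdot\partial_{\bar z}a+Y\cdot\partial_w\bar b\big](Z_t)=-m\,\E\,\gamma(0,Y).
\end{equation}
We have $|\gamma(\xi)|\le|\gamma|_u\,h_u(\xi)^{1/2}$. So (\ref{eq:S2}), the Cauchy--Schwarz inequality and (\ref{eq:S1}) give
\[
S^2\le m\,\E|\gamma|_u^2\cdot m\,\E\,h_u(0,Y)\le S\cdot m\,\E\,h_u(0,Y).
\]
Together with (\ref{eq:laplace}), this proves the theorem.
\end{proof}

\section{Proof of the entropic bound}\label{sec:proof}

We apply Theorem~\ref{thm:super} to a density that is concentrated near $w=0$ and does not depend on $\operatorname{Im}z$. The energy is then a function on $\R^3$. We bound it above at the origin and below near the real axis, and compare the two bounds using Lemma~\ref{lem:line}. Throughout this section, $\delta$ is small in terms of $d$.

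Let $\eps=\delta^{16}$ and $r=\delta^8$. For $w\in\C^d$, put
\[
\sigma=(|w|^2+\eps^2)^{1/2},\qquad \ell=\log\sigma^2,\qquad Q=\det\Lev\ell=\frac{\eps^2}{\sigma^{2d+2}},\qquad I_d=\int_{\C^d}Q=\frac{\pi^d}{d!}.
\]
The form $\Lev\ell$ is positive definite, with eigenvalues at most $\sigma^{-2}$.

Fix smooth cutoffs $\chi,\chi_1:\C^d\to[0,1]$. The function $\chi$ equals $1$ on $\{|w|\le1/4\}$ and vanishes outside $\{|w|\le1/3\}$. The function $\chi_1$ equals $1$ on $\{|w|\le1/8\}$ and vanishes outside $\{|w|\le1/4\}$. We regard functions supported in these balls as functions on the $w$-torus. Let
\[
p=\chi_1Q/I_d+c,
\]
where the constant $c\in[0,1]$ makes $p$ a probability density on the $w$-torus.

The $C^2$ norm of $\chi\ell$ on $\{|w|\ge1/4\}$ is bounded independently of $\eps$. So we can fix $\nu>0$, depending only on $d$, such that
\[
v=\nu\chi\ell\ \text{ is admissible}\qquad\text{and}\qquad m:=\nu^dI_d<1 .
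\]

Let $W$ have density $p$, and let $X'$ be uniform on $\T^d$. Take them independent of each other and of $(X,Y,\zeta_\delta)$. Put $Z=(X+\zeta_\delta+iX',\,W)$. Write $x=\operatorname{Re}z$, $s=\operatorname{Re}t_1$ and $\tau=t_2$. The density of $Z_t$ is
\[
q_t=\E\big[\varphi(x-X-sY)\,p(w-\tau Y)\big].
\]
It is smooth and does not depend on $\operatorname{Im}t_1$. By Theorem~\ref{thm:super},
\[
U(s,\tau):=\En(1-m+mq_t)
\]
is a smooth nonnegative function on $\R^3$ with $\Delta U\le4$.

\begin{lemma}\label{lem:upper}
$U(0)\le32\,m\nu L+C_d$.
\end{lemma}
\begin{proof}
On $\{|w|\le1/4\}$ we have $\MA(v)=\det(I+\nu\Lev\ell)$, and so
\[
\nu^dQ\le\MA(v)\le\nu^dQ+C_d\,\sigma^{2-2d}.
\]
Elsewhere, $|v|$ and $\MA(v)$ are at most $C_d$. The function $|\ell|\,\sigma^{2-2d}$ has integral at most $C_d$ over $\{|w|\le1/4\}$, and $-\ell\le2\log(1/\eps)$. Hence
\[
\int(-v)\,\MA(v)\le2\nu\log(1/\eps)\,\nu^dI_d+C_d=32\,m\nu L+C_d .
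\]

Since $X$ is uniform, $q_0=p(w)$. Thus $\mu_0=1-m+mp\le1+\MA(v)$. Also $\cE(v)\le0$, because $v\le0$. Let $u$ be admissible with $\max u=0$. By (\ref{eq:concave}),
\[
\cE(u)-\int u\,\mu_0\le\int(-v)\,\MA(v)+\int(-u)\big(\mu_0-\MA(v)\big)\le\int(-v)\,\MA(v)+\int(-u).
\]
Now apply (\ref{eq:L1}).
\end{proof}

The next lemma shows that mass near $w=0$ forces a logarithmic pole. It is the analogue of vanishing with high multiplicity.

\begin{lemma}\label{lem:pole}
Let $g$ be a smooth positive function on $\T^d$ with $g,\ |\nabla g|,\ \|D^2g\|\le\delta^{-7/2}$. Let $u\le0$ be admissible, and suppose that $\MA(u)\ge g(x)^dQ(w)$ on $\{|w|\le r\}$. Then
\[
u\le g(x)\log(\sigma^2/r^2)+1\qquad\text{on }\{|w|\le r\}.
\]
\end{lemma}
\begin{proof}
Let $\psi=g(x)\log(\sigma^2/r^2)-\sigma^{1/2}$. For a function $f$, write $\tilde f(\xi)=\Lev f(\xi)+\Lev f(j\xi)$, so that $h_f=|\xi|^2+\tilde f$. On $\{|w|\le r\}$ we have $\sigma\le2\delta^8$.

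The terms in the Hessian of $\psi$ in which a derivative falls on $g$ have size at most $C_d\,\delta^{-7/2}/\sigma$. A direct computation in $\C^d$ gives $\Lev\sigma^{1/2}\ge\frac1{16}\sigma^{-3/2}I$. Therefore, for $\xi\ne0$,
\[
h_\psi(\xi)\le g\,\tilde\ell(\xi)+\Big(1+C_d\,\delta^{-7/2}\sigma^{-1}-\tfrac1{16}\sigma^{-3/2}\Big)|\xi|^2<g\,\tilde\ell(\xi).
\]
The last step holds because $\sigma^{1/2}\le2\delta^4$ and $\delta$ is small.

Suppose that the maximum of $u-\psi$ on the compact set $\{|w|\le r\}\subset M$ is attained at an interior point. At that point $0<h_u\le h_\psi<g\,\tilde\ell$. Lemma~\ref{lem:linear} then gives $\MA(u)<g^d\det\Lev\ell=g^dQ$, contrary to the hypothesis. So the maximum is attained on $\{|w|=r\}$, where $u\le0$ and $\psi\ge-1$. Thus $u\le\psi+1$.
\end{proof}

\begin{lemma}\label{lem:lower}
If $|\tau|\le\eps/8$, then $U(s,\tau)\ge\frac13\,m\nu L\,\Lambda_s$.
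\end{lemma}
\begin{proof}
Let $\mu'=1-\frac m2+\frac m2q_t$. By Theorem~\ref{thm:alesker}, there is an admissible $u$ with $\MA(u)=\mu'$ and $\max u=0$. Use $u$ as a competitor in the definition of $\En(\mu_t)$. Since $\En(\mu')\ge0$, the bound (\ref{eq:L1}) gives
\begin{equation}\label{eq:test}
U(s,\tau)\ge\En(\mu')+\frac m2\int(-u)(q_t-1)\ge\frac m2\,\E[-u(Z_t)]-C_d .
\end{equation}

For $|w|\le r$ we have $|w-\tau Y|\le1/8$ and $\sigma(w-\tau Y)\le\frac98\sigma(w)$. Since $(9/8)^{2d+2}\le2^d$, it follows that $p(w-\tau Y)\ge2^{-d}Q(w)/I_d$. Hence, on $\{|w|\le r\}$,
\[
\MA(u)\ge\frac{\nu^d}{2^{d+1}}\,\rho_s(x)\,Q(w)\ge g(x)^dQ(w),\qquad\text{where }g=\frac\nu4\,\rho_s^{1/d}.
\]
The density $\rho_s$ is an average of translates of $\varphi$, so it also satisfies (\ref{eq:noise}). Thus $g$ and its first two derivatives are at most $C_d\,\delta^{-3}\le\delta^{-7/2}$, and Lemma~\ref{lem:pole} applies.

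The event $|W|\le\delta^{12}/2$ has probability at least $1/2$, since $p$ is concentrated at scale $\eps=\delta^{16}$. It is independent of $X+sY+\zeta_\delta$. On this event, the $w$-coordinate of $Z_t$ has norm at most $\delta^{12}$, so $\sigma^2/r^2\le2\delta^8\le\delta^7$. Lemma~\ref{lem:pole} then gives $-u(Z_t)\ge7L\,g(X+sY+\zeta_\delta)-1$. Off this event we use $-u\ge0$. Therefore
\[
\E[-u(Z_t)]\ge\frac72L\int g\,\rho_s-1=\frac78\,\nu L\,\Lambda_s-1 .
\]
By (\ref{eq:test}), $U(s,\tau)\ge\frac7{16}m\nu L\Lambda_s-C_d$. Since $\Lambda_s\ge1$ and $L$ is large in terms of $d$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
The function $F(t)=U(t)+\frac23(16-|t|^2)$ is superharmonic on $\R^3$. On the ball of radius $4$ it satisfies $F\ge U\ge0$. By Lemma~\ref{lem:upper}, $F(0)\le33\,m\nu L$ for small $\delta$. Apply Lemma~\ref{lem:line} with $\eta=\eps/8$, so that $\log(1/\eta)\le17L$. Using Lemma~\ref{lem:lower} on its left side, we obtain
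\[
\tfrac13\,m\nu L\int_\delta^1\Lambda_s\,\frac{\dd s}s\le C_0\cdot17L\cdot33\,m\nu L .
\]
The factor $m\nu$, which is the only one that depends on $d$, cancels.
\end{proof}

\section{Proving the bound for general $k$}\label{sec:flats}

\begin{proof}[Proof of Theorem~\ref{thm:flats}]
We may assume that $\cV$ is finite. Put $n_0=n-k+1$. Choose coordinates $\R^n=\R^k\times\R^{n-k}$ in which every $V\in\cV$ projects onto $\R^k$. Then $V$ is the sum of lines $V_1,\dots,V_k$, where $V_i$ lies in the fixed $n_0$-dimensional space $W_i=\R e_i\times\R^{n-k}$.

The operators $E_{V_i}$ are commuting orthogonal projections, so $E_V=E_{V_1}\cdots E_{V_k}$. They also preserve order. Writing $M_if=\max_{V\in\cV}E_{V_i}f$, we get
\[
\max_{V\in\cV}E_Vf\le M_1\cdots M_kf .
\]

Apply Theorem~\ref{thm:main} to the action of $W_i$ and the function $f1_{\{f>\lambda/2\}}$. This gives
\[
P(M_if>\lambda)\le(2C/\lambda)^{n_0}\int_{\{f>\lambda/2\}}f^{n_0}\dd P .
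\]
Multiply by $p\lambda^{p-1}$ and integrate in $\lambda$ to obtain
\[
\|M_if\|_p^p\le(2C)^p\frac p{p-n_0}\|f\|_p^p .
\]
Using this $k$ times proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:diff}}\label{sec:diff}

In this section, $\lesssim$ hides constants that depend on $n$ and $A$. Let
\[
B_\eta f(x)=\frac1{\log(1/\eta)}\int_\eta^{1/2}\Big(\frac1{|\tau(x,r)|}\int_{\tau(x,r)}|f|\Big)\frac{\dd r}r .
\]
The theorem is clear for continuous $f$ with compact support, and such functions are dense in $L^n$. So it suffices to show that $\int_K B_\eta f\lesssim\|f\|_n$ for each unit cube $K$, uniformly for small $\eta$.

Split $K$ and $f$ into boundedly many pieces and choose orthonormal coordinates for each piece. We may then assume that $K$ is a Borel subset of $[0,1)^n$ and that $f$ is supported in a unit coordinate cube. Writing points as $(a,x)\in\R\times\R^d$, we may also assume that on $K$ the vector $v(a,x)$ is parallel to $(1,y(a,x))$, with $|y|\le1$. Set $y=0$ outside $K$. Let $F_b$ be the periodization of $|f(b,\cdot)|$, so that $\int\|F_b\|_{L^n(\T^d)}^n\dd b=\|f\|_n^n$.

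Fix $a$. Let $X$ be uniform on $[0,1)^d$, and put $Y=y(a,X)$ and $\delta=\eta^A$. For $(a,x)\in K$, the tube $\tau((a,x),r)$ has volume $\gtrsim r^{1+Ad}$ and lies in
\[
\{(a+s,\ x+sy+x'):\ |s|\le2r,\ |x'|\le2r^A\}.
\]
For $r\ge\eta$ we have $\delta\le r^A$. So the uniform density on the ball of radius $2r^A$ is $\lesssim$ the density of $\zeta_\delta$ convolved with the uniform density on the ball of radius $3r^A$. By H\"older's inequality, the integral over $\{x:(a,x)\in K\}$ of the mean of $|f|$ on the tube is
\[
\lesssim\frac1r\int_{-2r}^{2r}\|F_{a+s}\|_n\,\Lambda_s^{d/n}\dd s .
\]
Integrate this against $\mathrm dr/r$. With $\mathrm d\beta(s)=\mathrm ds/\max(\delta,|s|)$ on $[-1,1]$, we get
\[
\int_{\{x:(a,x)\in K\}}B_\eta f(a,x)\dd x\lesssim\frac1L\int\|F_{a+s}\|_n\,\Lambda_s^{d/n}\dd\beta(s).
\]

For $|s|\le\delta$, the bound (\ref{eq:noise}) gives $\rho_s\le e$, and so $\Lambda_s\le e$. Combining this with Theorem~\ref{thm:entropy} for $Y$ and for $-Y$ gives $\int\Lambda_s\dd\beta\lesssim L$. By H\"older's inequality, the right side above is therefore
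\[
\lesssim\Big(\frac1L\int\|F_{a+s}\|_n^n\dd\beta(s)\Big)^{1/n}.
\]
The measure $\beta$ has total mass $2+2L$. Integrating over $a\in[0,1)$ and using Jensen's inequality gives $\int_KB_\eta f\lesssim\|f\|_n$, as required. \qed

\end{document}
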